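\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{frontmatter}

\title{Minimax contours and zero asymptotics of Rodrigues transforms of arbitrary complex polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let the zeros of the polynomials $P_n$ have an arbitrary limit distribution $\mu$ with compact support in the complex plane. We study what happens to the zeros when $P_n$ is differentiated about $tn$ times, is inserted in the Rodrigues formula for Laguerre polynomials with varying complex parameters, or is evolved by the heat flow.

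In each case a minimax problem over contours gives an upper bound for the limiting potential, and we find a necessary and sufficient condition for this bound to be attained. The condition holds if $P_n$ has $o(n)$ distinct zeros, and it holds for any sequence after a subexponentially small random displacement of the zeros. It also holds, in probability, for independent zeros with law $\mu$. This solves the problem of repeated differentiation with no assumption of symmetry or regularity on $\mu$. A version for characteristic polynomials proves the circular-to-semicircular and semicircular-to-circular conjectures of Hall and Ho.

The lower bound comes from an exact identity that pairs a contour with a path crossing it. It requires neither saddle points nor curves with the $S$-property.
\end{abstract}

\end{frontmatter}

\section{Introduction}\label{sec:intro}

The rescaled Laguerre polynomials are given, for every complex value of the parameter, by the Rodrigues formula
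\begin{equation}\label{rodr}
L_n^{(\alpha_n)}(nz)=\frac1{n!}\,z^{-\alpha_n}e^{nz}\frac{d^n}{dz^n}\bigl[z^{\alpha_n+n}e^{-nz}\bigr].
\end{equation}
Suppose that $\alpha_n/n\to A\notin\R$. Atia, Mart\'{\i}nez-Finkelshtein, Mart\'{\i}nez-Gonz\'alez and Thabet \cite{AMMT} proved that the zeros then accumulate on a trajectory of the quadratic differential $-((z-A)^2-4z)z^{-2}dz^2$. They used the critical graph of this differential to find a contour to which the theory of Stahl \cite{Stahl} and of Gonchar and Rakhmanov \cite{GR} applies. For real $A$ the limit may depend on the distance from $\alpha_n$ to the integers \cite{KM}.

The function differentiated in \eqref{rodr} has no zeros away from the origin. Our purpose is to let it have zeros anywhere. We consider monic polynomials $P_n$ such that
\begin{equation}\label{hyp}
\text{all zeros of $P_n$ lie in $|w|\le R$,}\qquad \frac1n\sum_{P_n(x)=0}\delta_x\stackrel{*}{\longrightarrow}\mu,
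\end{equation}
where zeros are counted with multiplicity, and we put
$$
\theta=\mu(\C)\ge0,\qquad U(w)=\int\log|w-x|\,d\mu(x).
$$
We apply to $P_n$ one of the following three operators, in which $k_n/n\to t$ and $\alpha_n/n\to A$:
\begin{align}
T_nP&=\frac1{k_n!}\,P^{(k_n)}, && 0<t<\theta; \tag{D}\\
T_nP&=\frac{z^{-\alpha_n}e^{nz}}{k_n!}\frac{d^{k_n}}{dz^{k_n}}\bigl[z^{\alpha_n+k_n}e^{-nz}P\bigr], && t>0,\ A\notin\R; \tag{L}\\
T_nP&=\exp\Bigl(\frac{\tau}{2n}\frac{d^2}{dz^2}\Bigr)P, && \theta>0,\ \tau\in\C\setminus\{0\}. \tag{H}
\end{align}
The limit $\lambda$ of $n^{-1}\deg T_nP_n$ equals $\theta-t$, $\theta+t$ and $\theta$, respectively. Formula \eqref{rodr} is case (L) with $P_n\equiv1$ and $k_n=n$. The problem is to find the limit distribution of the zeros of $T_nP_n$.

Case (D) has received the most attention. For real zeros the evolution obeys a transport equation of Steinerberger \cite{Ste} and is described by free convolution powers \cite{HK}. For complex zeros, Mart\'{\i}nez-Finkelshtein and Rakhmanov \cite{MFR} showed that the Cauchy transform of the limit is governed near infinity by a Hopf equation, but this does not locate the zeros. B\o gvad, H\"agg and Shapiro \cite{BHS} treated powers of a fixed polynomial by the saddle point method.

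The measure $\mu$ alone does not determine the answer, as the example $z^n-1$ shows. It is therefore customary to take the zeros independent with law $\mu$. Kabluchko \cite{Kab} proved that one differentiation then preserves $\mu$, and this was extended to slowly growing $k_n$ in \cite{MV} and, for large classes of measures, to $k_n=o(n/\log n)$ in \cite{ANP}. For $k_n\sim tn$ and rotation invariant $\mu$, the limit was predicted by O'Rourke and Steinerberger \cite{OS}; the prediction was confirmed for polynomials with independent coefficients in \cite{FY,HK,HHJK2}. Case (H) is the subject of conjectures of Hall and Ho \cite{HH} on random matrices, whose analogues for independent coefficients were proved in \cite{HHJK1}. This literature is growing quickly, and special cases of the results below may have been obtained independently. We know of no earlier theorem that identifies the limit for a general $\mu$ in the plane.

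We show that the answer is given by a minimax formula. In case (D), with independent zeros of arbitrary compactly supported law $\mu$, the limit distribution of the zeros of $P_n^{(k_n)}$ is $\Delta u/(2\pi(1-t))$, where
\begin{equation}\label{uD}
u(z)=\inf_{\Gamma}\ \max_{w\in\Gamma}\ \bigl(U(w)-t\log|w-z|\bigr)
\end{equation}
and $\Gamma$ runs over the Jordan curves surrounding $z$. This is a consequence of a deterministic result, Theorem~\ref{thm:main}, which characterizes the sequences obeying the minimax law in all three cases.

Cauchy's formula shows at once that $u$ is an upper bound for the limiting potential. The difficulty is to exclude cancellation in the integral, since the best contour may run through the zeros of $P_n$, where $U$ need not even be continuous. In Section~\ref{sec:barriers} we construct a path that crosses the contours and along which the integrand is large. In Section~\ref{sec:aux} we pair this path with the contour. The resulting identity is of the same kind as the twisted period relations of Cho and Matsumoto \cite{CM}, with the number of singular points growing with $n$. It shows that the integrals obtained by deleting one zero cannot all be small. The asymptotic results are stated and proved in Section~\ref{sec:asympt}. The general plan of combining an upper bound for potentials with an anticoncentration estimate is the usual one for random polynomials; see \cite{Kab}.

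\section{Minimax contours and barriers}\label{sec:barriers}

Fix $z\ne0$ and put $\rho=\min(1,|z|/4)$. Each of the three operators has the form
\begin{equation}\label{integral}
T_nP(z)=\int_{\Gamma_0}K_n(z,w)P(w)\,dw .
\end{equation}
In cases (D) and (L), $\Gamma_0$ is a small circle about $z$; in case (H) it is the line $\sqrt\tau\,\R$. The kernels are, respectively,
$$
\frac{1}{2\pi i\,(w-z)^{k_n+1}},\qquad
\frac{(w/z)^{\alpha_n}w^{k_n}e^{n(z-w)}}{2\pi i\,(w-z)^{k_n+1}},\qquad
\sqrt{\frac n{2\pi\tau}}\;e^{-n(w-z)^2/(2\tau)} .
$$
They are single-valued on a surface $\mathcal X$. In cases (D) and (H) this is the $w$-plane. In case (L) it is the plane of the variable $s=\log(w/z)$, viewed as a covering of $\C\setminus\{0\}$. We always use $w$ as the local coordinate, so a disc on $\mathcal X$ is a lift of a disc in the $w$-plane.

In cases (D) and (L), the points of $\mathcal X$ over $z$ are called \emph{poles}. The pole enclosed by $\Gamma_0$, which is $s=0$ in case (L), is denoted by $z_*$, and $\Delta_r$ is the disc of radius $r$ about $z_*$. Uniformly on compact sets without poles, $n^{-1}\log|K_n(z,w)|$ tends to
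$$
\varphi_z(w)=\begin{cases}
-t\log|w-z| & \text{in case (D)},\\
\Re\bigl(A\log(w/z)+z-w\bigr)+t\log|w|-t\log|w-z| & \text{in case (L)},\\
-\Re\bigl((w-z)^2/(2\tau)\bigr) & \text{in case (H)}.
\end{cases}
$$
Let $f=U+\varphi_z$, with $f=+\infty$ at the poles. This function is upper semicontinuous on $\mathcal X$ and subharmonic away from the poles.

In cases (D) and (L), a contour is \emph{admissible} if it is a piecewise smooth Jordan curve on $\mathcal X$ that surrounds $z_*$ and avoids the poles. In case (H), it is admissible if it is a polygonal line whose first and last edges go to infinity in the directions $-\sqrt\tau$ and $\sqrt\tau$. We define
\begin{equation}\label{udef}
u(z)=\inf_{\Gamma\text{ admissible}}\ \max_{\Gamma}f .
\end{equation}

We call $z$ \emph{regular} if $z\neq0$ and $U(z)>-\infty$; almost every point is regular. A \emph{rational disc} is an open disc with rational centre and radius. The main result of this section says that the level $u(z)$ is also attained by paths transversal to the contours, and that these paths can be adapted to the polynomials.

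\begin{theorem}\label{thm:barrier}
Let the monic polynomials $Q_n$ satisfy \eqref{hyp}, let $z$ be regular, and let $c<u(z)$, $N>c$ and $\eps>0$. For all large $n$ there is a path $\gamma_n$ on $\mathcal X$, with endpoints $\zeta_0,\zeta_1$, such that:
\begin{enumerate}
\item[\rm(i)] the paths have bounded length and lie in a fixed compact set without poles, and their projections stay at distance at least $n^{-2}$ from the zeros of $Q_n$;
\item[\rm(ii)] $n^{-1}\log|Q_n|+\varphi_z$ is at least $c-\eps$ on $\gamma_n$, and at least $N$ at $\zeta_0$ and $\zeta_1$;
\item[\rm(iii)] in cases {\rm(D)} and {\rm(L)}, $\zeta_0\in\Delta_\rho$ and $\zeta_1\notin\Delta_{2\rho}$; in case {\rm(H)}, the endpoints lie on opposite sides of $\Gamma_0$, at distance at least $1$ from it;
\item[\rm(iv)] there is a finite family of rational discs, independent of $n$, such that each point $\zeta$ of the projection of $\gamma_n$ lies in a disc $B$ of the family with $n^{-1}\log|Q_n(\zeta)|\ge\max_{\overline B}U-\eps$.
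\end{enumerate}
\end{theorem}

The proof has three steps:
\begin{itemize}
\item we find small circles on which $|Q_n|$ is not much smaller than the value predicted by $U$ at the centre (Lemma~\ref{lem:circles});
\item we show that the set $\{f\ge c\}$ connects two points where $f$ is very large (Lemma~\ref{lem:connected});
\item we follow this connected set along a finite chain of such circles.
\end{itemize}
The first step is a form of the classical averaging argument for the minimum modulus.

\begin{lemma}\label{lem:circles}
Let $U(b)>-\infty$ and $\delta>0$. The following holds for every sufficiently small $r>0$. There is a circle about $b$, of radius in $(r,2r)$, on which $U\ge U(b)-\delta$. For all large $n$ there is also such a circle, depending on $n$, on which $n^{-1}\log|Q_n|\ge U(b)-\delta$ and whose distance from the zeros of $Q_n$ is at least $n^{-2}$.
\end{lemma}

\begin{proof}
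The function $\psi_r(d)=r^{-1}\int_r^{2r}\log|\sigma-d|\,d\sigma$ is continuous for $d\ge0$. It is at least $\log(d-2r)$ if $d\ge4r$, and at least $\log(r/2)-1$ for every $d$. Hence
$$
\psi_r(d)\ge\log d-13\min(1,r/d).
$$
Since $\mu(\{b\})=0$, for small $r$ we have $\int\psi_r(|x-b|)\,d\mu(x)>U(b)-\delta/2$. This integral is the mean over $\sigma\in(r,2r)$ of
$$
m(\sigma)=\int\log\bigl|\sigma-|x-b|\bigr|\,d\mu(x),
$$
and $U\ge m(\sigma)$ on the circle $|w-b|=\sigma$. The first assertion follows.

Define $m_n$ in the same way from the normalized zero-counting measure of $Q_n$. By \eqref{hyp}, its mean exceeds $U(b)-\delta/2$ for large $n$. The functions $m_n$ are uniformly bounded above. The radii lying within $n^{-2}$ of a number $|x-b|$ with $Q_n(x)=0$ form a set of length $O(1/n)$. Therefore $m_n(\sigma)\ge U(b)-\delta$ for some $\sigma$ outside this set.
\end{proof}

\begin{lemma}\label{lem:connected}
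Let $c<u(z)$ and $N>c$. There is a connected set $C\subset\{f\ge c\}$ containing points $b_0,b_1$ with $f(b_0),f(b_1)\ge N$. In cases {\rm(D)} and {\rm(L)} we may take $b_0=z_*$ and $b_1\notin\Delta_{3\rho}$. In case {\rm(H)} we may take them on opposite sides of $\Gamma_0$, at distance at least $2$ from it.
\end{lemma}

\begin{proof}
In cases (D) and (L), let $C$ be the component of the closed set $\{f\ge c\}$ that contains $z_*$. A bounded component of a closed plane set is surrounded by a Jordan polygon that misses the set (Zoretti's theorem, see \cite{Why}). Such a polygon would be admissible and would give $u(z)<c$. So $C$ is unbounded in the plane $\mathcal X$. In case (D) this suffices, because $f\to+\infty$ at infinity.

In case (L), suppose that $f<N$ on $C\setminus\Delta_{3\rho}$; in particular, $z_*$ is the only pole in $C$. Put $g=f$ on $C$ and $g=c$ elsewhere. Then $g$ is upper semicontinuous and $g\ge c$. If $b\ne z_*$ and $g(b)>c$, Lemma~\ref{lem:circles} gives arbitrarily small circles about $b$ on which $f>c$. They meet $C$, so they lie in $C$. Thus at every point other than $z_*$, the function $g$ satisfies the submean inequality on arbitrarily small circles. Hence it is subharmonic there \cite[\S3.2]{AG}.

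Being bounded near $s=\infty$, $g$ extends subharmonically to that point by its upper limit. Since $\Im A\ne0$, we have $f\to-\infty$ in one direction along the line $\Re s=1$, so $g=c$ on a half-line. A half-line is not thin at infinity \cite[\S3.8]{Ran}. Therefore $g(s)\to c$ as $s\to\infty$. For $c<c'<u(z)$, the component of $\{f\ge c'\}$ containing $z_*$ is then bounded, contrary to the first paragraph.

In case (H), write $w=\sqrt\tau(\xi+i\eta)$ and $z=\sqrt\tau(x+iy)$, so that
$$
\varphi_z=\tfrac12(\eta-y)^2-\tfrac12(\xi-x)^2 .
$$
Choose $\eta_0\ge 2/|\sqrt\tau|$ so large that on the lines $\eta=\pm\eta_0$ we have $|\partial U/\partial\xi|<1$, and $f\ge N$ for $|\xi-x|\le1$. Then choose $\xi_0$ such that $f<c$ for $|\xi|\ge\xi_0$, $|\eta|\le\eta_0$.

A polygonal line in $\{f<c\}$ joining the vertical sides of the rectangle $|\xi|\le\xi_0$, $|\eta|\le\eta_0$ would extend to an admissible contour and give $u(z)<c$. Hence the closed set $\{f\ge c\}$ contains a connected set joining the horizontal sides. Along each of these sides $f$ increases towards the segment $|\xi-x|\le1$. We can therefore extend the connected set to the points $\sqrt\tau(x\pm i\eta_0)$.
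\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Apply Lemma~\ref{lem:connected} with $N+2\eps$ in place of $N$, and put $\delta=\eps/2$. The function $U$ is finite at every point of $C$, including the poles, since $z$ is regular. For each $b\in C$ choose $r_b<\rho/4$ such that Lemma~\ref{lem:circles} applies and the following holds on the closed disc of radius $3r_b$ about $b$:
\begin{itemize}
\item $U\le U(b)+\delta$, and there is no pole other than possibly $b$;
\item $|\varphi_z-\varphi_z(b)|\le\delta$ if $b$ is not a pole, and $\varphi_z\ge N-U(b)+\delta$ if it is.
\end{itemize}
As $C$ is connected, finitely many of the open discs of radius $r_b$, including those about $b_0$ and $b_1$, have connected union. For large $n$, enlarge each of them to the disc bounded by the circle from Lemma~\ref{lem:circles}. On that circle, $n^{-1}\log|Q_n|+\varphi_z$ is at least $f(b)-\eps$ if $b$ is not a pole, and at least $N$ if it is.

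Discard every enlarged disc that is contained in another. Two remaining discs that intersect have intersecting boundaries, so the union of the remaining circles is connected. Let $\gamma_n$ be a simple path in this union, from the boundary of a disc containing $b_0$ to the boundary of a disc containing $b_1$.

If a disc whose centre $b$ is not a pole contains $b_j$, then $f(b)\ge f(b_j)-\eps\ge N+\eps$. This gives (ii). Properties (i) and (iii) follow from the choice of the radii. For (iv), take for each centre $b$ a rational disc lying between the closed disc of radius $2r_b$ and the disc of radius $3r_b$.
\end{proof}

We shall also need a lower bound for $u$ far from the zeros.

\begin{lemma}\label{lem:growth}
For every large $r$ there is a regular point $z$ with $|z|=r$ and $u(z)\ge\lambda\log r-O(1)$.
\end{lemma}

\begin{proof}
In cases (D) and (L) take $z=-r$. Every admissible contour meets the half-line $w=-r-d$, $d>0$, issuing from $z_*$. In case (D), on this half-line,
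$$
f\ge\theta\log(r+d-R)-t\log d\ge(\theta-t)\log(r-R).
$$
In case (L), if $r\ge2|A|$, then $f\ge\theta\log(r-R)+t\log r+d/2-t\log d$ there. In case (H) take $z=r\sqrt\tau/|\sqrt\tau|$. Every admissible contour meets the line $z+i\sqrt\tau\,\R$, on which $\varphi_z\ge0$ and $U\ge\theta\log(r-R)$.
\end{proof}

\section{Auxiliary constructions}\label{sec:aux}

We use the following facts \cite[Theorem 4.1.9]{Hor}. A sequence $v_n$ of subharmonic functions in $\C$ that is locally bounded above has a subsequence that either tends locally uniformly to $v\equiv-\infty$, or converges in $L^1_{\rm loc}$ to a subharmonic function $v$. Along such a subsequence, $\limsup v_n=v$ almost everywhere, and
\begin{equation}\label{hartogs}
\limsup_n\ \max_E\,(v_n+g)\le\max_E\,(v+g)
\end{equation}
for every compact $E$ and continuous $g$. By \eqref{hyp}, $n^{-1}\log|P_n|\to U$ in $L^1_{\rm loc}$. Put
$$
u_n(z)=\frac1n\log|T_nP_n(z)|,
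$$
and let $\|\cdot\|_D$ denote the supremum norm on a disc $D$.

\begin{proposition}\label{prop:upper}
For every sequence satisfying \eqref{hyp}, we have $u_n(z)\le(\lambda+o(1))\log^+|z|+O(1)$ uniformly in $z$, and
$$
\limsup_n u_n(z)\le u(z),\qquad z\ne0 .
$$
\end{proposition}

\begin{proof}
By \eqref{integral}, $u_n\le O(1)$ on the circle $|z|=2$. The first assertion follows from the maximum principle and the value of the degree.

In cases (D) and (H), we may replace $\Gamma_0$ in \eqref{integral} by any admissible contour. In case (L), the integral over an admissible contour equals $T_nP_n(z)\sum_{m\in I}e^{2\pi i m\alpha_n}$, where the finite set $I\ni0$ labels the enclosed poles. Since $\Im A\neq0$, one term dominates this sum, and the sum has modulus at least $1/2$ for large $n$. Now apply \eqref{hartogs} to $n^{-1}\log|P_n|$ on the contour. In case (H) the unbounded edges are controlled by the Gaussian decay of the kernel.
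\end{proof}

The next lemma allows us to multiply the integrand by $o(n)$ linear factors at a subexponential cost. Put $y=1/(w-z)$ in cases (D) and (L), and $y=w$ in case (H).

\begin{lemma}\label{lem:mult}
Let $D$ be an open disc containing $z$. There is a constant $C_0$ such that, for all large $n$, all polynomials $G$ and $0\le j\le n$,
$$
\Bigl|\int_{\Gamma_0}K_n(z,w)\,y^jG(w)\,dw\Bigr|\le C_0^{\,j}\,\|T_nG\|_D .
$$
\end{lemma}

\begin{proof}
Denote the integral by $I_j(z)$, so that $I_0=T_nG$. Differentiation in $z$ gives, in the three cases respectively,
$$
I_{j+1}=\frac{I_j'}{k_n+j+1},\qquad
I_{j+1}=\frac{I_j'+(\alpha_n/z-n)I_j}{k_n+j+1},\qquad
I_{j+1}=zI_j+\frac\tau n I_j' .
$$
Take a closed disc of radius $d$ about $z$ contained in $D\setminus\{0\}$. Apply Cauchy's estimate $j$ times, reducing the radius by $d/j$ each time. Each step multiplies the bound by $O(1+j/(dn))=O(1)$.
\end{proof}

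Let $E_n$ be a set of $o(n)$ points of the disc $|w|\le R$, with $0\in E_n$. Put $m_x=(w-x)/(w-z)$ in cases (D) and (L), and $m_x=w-x$ in case (H). In all cases $m_x$ is a linear function of $y$ with bounded coefficients. Define
$$
\Pi_n=\prod_{x\in E_n}m_x,\qquad Q_n=P_n\prod_{x\in E_n}(w-x),\qquad F_n=K_n(z,\cdot)\,P_n\Pi_n .
$$
The polynomials $Q_n$ satisfy \eqref{hyp}. Moreover, $n^{-1}\log|F_n/Q_n|\to\varphi_z$ uniformly on compact sets without poles.

The logarithmic derivative of $F_n$ is rational:
$$
\Lambda_n(w)=\frac{F_n'(w)}{F_n(w)}=\sum_x\frac{e_x}{w-x}+\beta_0+\beta_1w,\qquad \sum_x|e_x|+|\beta_1|=O(n).
$$
Here $x$ runs over the distinct zeros of $Q_n$ and, in cases (D) and (L), the point $z$. We introduce the rational function
\begin{equation}\label{Phi}
\begin{split}
\Phi_n(\zeta)&=\int_{\Gamma_0}F_n(w)\,\frac{\Lambda_n(w)-\Lambda_n(\zeta)}{w-\zeta}\,dw\\
&=\beta_1\int_{\Gamma_0}F_n\,dw-\sum_x\frac{e_x}{\zeta-x}\int_{\Gamma_0}\frac{F_n(w)}{w-x}\,dw .
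\end{split}
\end{equation}

\begin{proposition}\label{prop:pairing}
Let $z$ be regular, $c<u(z)$ and $\eps>0$. There are paths $\gamma_n$ with properties {\rm(i)} and {\rm(iv)} of Theorem~\ref{thm:barrier} such that, for all large $n$,
$$
\max_{\gamma_n}|\Phi_n|\ge e^{n(c-2\eps)} .
$$
\end{proposition}

\begin{proof}
Consider the Cauchy integral
$$
h(\zeta)=\frac1{2\pi i}\int_{\Gamma_0}\frac{F_n(w)}{w-\zeta}\,dw .
$$
In cases (D) and (L) we take $\Gamma_0$ so small that $\zeta$ lies outside it; then $h$ is holomorphic in $\C\setminus\{z\}$. In case (H) we take $\zeta$ on one side of $\Gamma_0$ and continue $h$ to an entire function. Integration by parts shows that $h'$ is the Cauchy integral of $F_n'=\Lambda_nF_n$. Hence $2\pi i(h'-\Lambda_nh)=\Phi_n$, that is,
\begin{equation}\label{identity}
\Bigl(\frac h{F_n}\Bigr)'=\frac{\Phi_n}{2\pi i\,F_n}\qquad\text{on }\mathcal X .
\end{equation}

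Choose $N>c$ as follows. In cases (D) and (L), we require that the integrals of $|F_n|$ over $\partial\Delta_\rho$ and $\partial\Delta_{3\rho}$ be at most $e^{n(N-1)}$ for large $n$. In case (H), we require this of the integral over $\Gamma_0$. Let $\gamma_n$ be given by Theorem~\ref{thm:barrier}. We claim that, for large $n$,
\begin{equation}\label{jump}
\Bigl|\frac h{F_n}(\zeta_1)-\frac h{F_n}(\zeta_0)\Bigr|\ge\frac12 .
\end{equation}

In case (H), $h$ equals the Cauchy integral at one endpoint, and differs from it by $\pm F_n$ at the other. By (ii) and (iii), the two values of $h/F_n$ are $o(1)$ and $\pm1+o(1)$.

In cases (D) and (L), let $F_*$ be the branch of $F_n$ on $\Delta_{3\rho}$. If $|\zeta-z|\ge2\rho$, integration over $\partial\Delta_\rho$ gives $h(\zeta)=O(e^{n(N-1)})$. If $|\zeta-z|<2\rho$, the residue theorem for $\Delta_{3\rho}$ gives
$$
h(\zeta)=-F_*(\zeta)+O(e^{n(N-1)}).
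$$
Thus $h/F_n=-1+o(1)$ at $\zeta_0$. At $\zeta_1$ its value is $o(1)$, unless $\zeta_1$ lies over the disc $|w-z|<2\rho$ on another sheet. In that event the value is $-e^{-2\pi i m\alpha_n}+o(1)$ with an integer $m\ne0$, and $|e^{-2\pi i m\alpha_n}|$ is exponentially large or exponentially small. This proves \eqref{jump}.

Finally, integrate \eqref{identity} along $\gamma_n$. The length of $\gamma_n$ is bounded, and $|F_n|\ge e^{n(c-\eps-o(1))}$ on it. So \eqref{jump} gives the assertion.
\end{proof}

\section{Asymptotics of the zeros}\label{sec:asympt}

\subsection{The minimax law}

We say that $P_n$ \emph{obeys the minimax law} if
\begin{equation}\label{law}
u_n\to u\ \text{ in }L^1_{\rm loc}(\C),\qquad
\frac1n\sum_{T_nP_n(x)=0}\delta_x\stackrel{*}{\longrightarrow}\nu=\frac1{2\pi}\Delta u,\qquad \nu(\C)=\lambda .
\end{equation}
The Laplacian is taken in the sense of distributions, and the last condition says that no mass escapes to infinity. Given a disc $D$ and $\eps>0$, we call a zero $x$ of $P_n$ \emph{$(D,\eps)$-exceptional} if deleting it increases the transform exponentially:
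$$
\Bigl\|T_n\frac{P_n}{w-x}\Bigr\|_D>e^{\eps n}\,\|T_nP_n\|_D .
$$

\begin{theorem}\label{thm:main}
Assume \eqref{hyp}, and let $T_n$ be any of the operators {\rm(D)}, {\rm(L)}, {\rm(H)}. The sequence $P_n$ obeys the minimax law if and only if, for every rational disc $D$ and every $\eps>0$, the number of distinct $(D,\eps)$-exceptional zeros of $P_n$ is $o(n)$.
\end{theorem}

Here $n$ may run through any subsequence of the integers. The following consequence is immediate.

\begin{corollary}\label{cor:few}
If $P_n$ satisfies \eqref{hyp} and has $o(n)$ distinct zeros, then it obeys the minimax law.
\end{corollary}

This covers the powers of any fixed polynomial, the setting of \cite{BHS}. For $P_n\equiv1$ and $k_n=n$ in case (L), it gives the convergence of the zero distribution of the Laguerre polynomials \eqref{rodr}, first proved in \cite{AMMT}. The stationary points of $f$ are then the roots of
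$$
w^2-(A+z)w+(A+1)z=0 .
$$
The discriminant of this equation is $(z-A)^2-4z$, the polynomial that defines the quadratic differential of \cite{AMMT}.

For a measure $\mu$ with nonatomic part $\mu_c$, let $\omega(\delta)$ be the supremum of the $\mu_c$-measures of closed discs of radius $\delta$. Then $\omega(\delta)\to0$ as $\delta\to0$.

\begin{theorem}\label{thm:random}
The following statements hold for each of the three operators.
\begin{enumerate}
\item[\rm(a)] {\bf (Independent zeros.)} Let $\mu$ be any compactly supported probability measure, and let the $n$ zeros of $P_n$ be independent with law $\mu$. Then \eqref{law} holds in probability. It holds almost surely if $\int_0^1\omega(\delta)\,d\delta/\delta<\infty$.
\item[\rm(b)] {\bf (Small perturbations.)} Take any sequence satisfying \eqref{hyp}. Displace its zeros by independent random variables, uniformly distributed in the disc $|w|\le\sigma_n$, where $\sigma_n\to0$ and $\log\sigma_n=o(n)$. Then the new sequence obeys the minimax law almost surely.
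\end{enumerate}
\end{theorem}

In particular, $u$ always agrees almost everywhere with a subharmonic function. By Proposition~\ref{prop:upper} and part (b), this function is the largest limiting potential compatible with $\mu$.

\begin{corollary}\label{cor:small}
In the setting of Theorem~\ref{thm:random}(a), let $k_n=o(n)$. Then the normalized zero-counting measures of $P_n^{(k_n)}$ converge to $\mu$ in probability, and almost surely under the same integral condition.
\end{corollary}

\begin{remark}
Suppose that $\mu$ is rotation invariant. In case (D), the circles $|w|=r$ give an upper bound for \eqref{uD}, and the radial half-line from $z$ gives the same lower bound. Hence
$$
u(z)=\inf_{r>|z|}\bigl(U(r)-t\log(r-|z|)\bigr).
$$
At a stationary radius $r$, with $m=\mu(|w|\le r)$, we get $|z|=r(1-t/m)$. This is the rule of \cite{OS,HK}.

For the uniform measure on the unit circle, $u(z)=-t\log(1-|z|)$ when $|z|\le1-t$. On the other hand, all zeros of the derivatives of $z^n-1$ are at the origin. So the condition in Theorem~\ref{thm:main} cannot be omitted.
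\end{remark}

\subsection{Characteristic polynomials of random matrices}

Consider random $n\times n$ matrices
\begin{equation}\label{model}
X_n=Y_n+\sum_{j\le 2n^2}\xi_{j,n}B_{j,n},
\end{equation}
where $Y_n$ and $B_{j,n}$ are deterministic. For each $n$, the $\xi_{j,n}$ are independent real random variables with densities bounded by $e^{o(n)}$. We assume that every matrix unit is a complex linear combination of the $B_{j,n}$, with coefficients bounded by $e^{o(n)}$. Both bounds are understood to be uniform in the indices. The Ginibre ensemble and the Gaussian unitary ensemble (GUE) are of this form, as are their sums with arbitrary deterministic matrices.

\begin{theorem}\label{thm:matrix}
If $P_n(w)=\det(w-X_n)$ satisfies \eqref{hyp} almost surely, then it obeys the minimax law almost surely, for each of the three operators.
\end{theorem}

The next statement contains the circular-to-semicircular and semicircular-to-circular conjectures of \cite{HH}. The Ginibre ensemble and the GUE satisfy its respective hypotheses; see \cite{BS}.

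\begin{corollary}\label{cor:HH}
Let $P_n$ be as in Theorem~\ref{thm:matrix}.
\begin{enumerate}
\item[\rm(a)] If $\mu$ is uniform on the unit disc, then almost surely the zeros of $\exp(-\frac1{2n}\frac{d^2}{dz^2})P_n$ have the semicircle law on $[-2,2]$ as their limit distribution.
\item[\rm(b)] If $\mu$ is the semicircle law on $[-2,2]$, then almost surely the zeros of $\exp(\frac1{2n}\frac{d^2}{dz^2})P_n$ have the uniform law on the unit disc as their limit distribution.
\end{enumerate}
\end{corollary}

\subsection{Proofs of the asymptotic results}

We first reduce the minimax law to a lower bound on discs.

\begin{lemma}\label{lem:reduction}
Assume \eqref{hyp}. Suppose that for every regular $z$ and every rational disc $D\ni z$,
\begin{equation}\label{lower}
\liminf_n\frac1n\log\|T_nP_n\|_D\ge u(z).
\end{equation}
Then \eqref{law} holds.
\end{lemma}

\begin{proof}
Let $v$ be the limit of a subsequence of $u_n$. By Proposition~\ref{prop:upper}, $v\le u$ almost everywhere and $v\le\lambda\log^+|z|+O(1)$. By \eqref{hartogs} and \eqref{lower}, $\max_{\overline D}v\ge u(z)$. Shrinking $D$ and using upper semicontinuity, we get $v(z)\ge u(z)$ at every regular point.

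Lemma~\ref{lem:growth} now shows that $v\not\equiv-\infty$ and that $\max_{|z|=r}v=\lambda\log r+O(1)$. So the Riesz measure of $v$ has mass $\lambda$. Every limit $v$ equals $u$ almost everywhere, and hence the whole sequence converges. Taking Laplacians gives the convergence of the zero-counting measures.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume the condition on exceptional zeros. Fix a regular $z$, a rational disc $D\ni z$, and numbers $c<u(z)$ and $\eps>0$. Let $E_n$ consist of the origin and the $(D,\eps)$-exceptional zeros of $P_n$. We estimate the integrals in the second line of \eqref{Phi}.

The functions $\Pi_n$ and $\Pi_n/(w-x)$, $x\in E_n$, are polynomials in $y$ of degree $o(n)$ with coefficients bounded by $e^{o(n)}$. So is $\Pi_n/(w-z)$ in cases (D) and (L). By Lemma~\ref{lem:mult} with $G=P_n$, the corresponding integrals are at most $e^{o(n)}\|T_nP_n\|_D$ in modulus.

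Every remaining $x$ is a zero of $P_n$ that is not exceptional. Lemma~\ref{lem:mult} with $G=P_n/(w-x)$ then gives
$$
\Bigl|\int_{\Gamma_0}\frac{F_n(w)}{w-x}\,dw\Bigr|\le e^{o(n)}\Bigl\|T_n\frac{P_n}{w-x}\Bigr\|_D\le e^{\eps n+o(n)}\|T_nP_n\|_D ,
$$
uniformly in $x$. On the path $\gamma_n$ of Proposition~\ref{prop:pairing} we have $|\zeta-x|\ge n^{-2}$ for all $x$ in \eqref{Phi}, and $\sum|e_x|+|\beta_1|=O(n)$. Therefore
$$
e^{n(c-2\eps)}\le\max_{\gamma_n}|\Phi_n|\le e^{\eps n+o(n)}\|T_nP_n\|_D .
$$
Letting $\eps\to0$ and $c\to u(z)$, we obtain \eqref{lower}, and hence \eqref{law}.

Conversely, assume \eqref{law}, and let $v$ be the subharmonic function equal to $u$ almost everywhere. Convergence in $L^1_{\rm loc}$ gives
$$
\liminf_n\frac1n\log\|T_nP_n\|_D\ge\sup_Dv=\max_{\overline D}v .
$$
For any choice of zeros $x_n$ of $P_n$, the polynomials $G_n=P_n/(w-x_n)$ satisfy \eqref{hyp}. By Proposition~\ref{prop:upper} and \eqref{hartogs},
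$$
\limsup_n\frac1n\log\|T_nG_n\|_D\le\max_{\overline D}v .
$$
So for large $n$ there are no $(D,\eps)$-exceptional zeros at all.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
In both parts \eqref{hyp} holds almost surely, with a larger $R$ in part (b). Fix $D$ and $\eps$, and condition on all zeros but one. Then $P_n=(w-x)G$ with $G$ fixed, and $x$ is exceptional exactly when
$$
\|T_n(wG)-x\,T_nG\|_D<e^{-\eps n}\|T_nG\|_D .
$$
By the triangle inequality, the set of such $x$ has diameter at most $2e^{-\eps n}$.

In part (b), it follows that the probability of having an exceptional zero is $O(n\sigma_n^{-2}e^{-2\eps n})$. These probabilities are summable. The Borel--Cantelli lemma and Theorem~\ref{thm:main} apply, since it suffices to consider countably many pairs $(D,\eps)$.

In part (a), the number of distinct atoms of $\mu$ occurring among the zeros is $o(n)$ almost surely. Indeed, finitely many atoms carry all but an arbitrarily small part of the atomic mass, and the law of large numbers applies to the rest. Let $Z_n$ be the number of exceptional zeros that are not atoms of $\mu$. Then $\mathbb E Z_n\le n\,\omega(2e^{-\eps n})$, so
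$$
\mathbb P(Z_n>\eta n)\le\eta^{-1}\omega(2e^{-\eps n})\to0,\qquad \eta>0 .
$$
Thus every subsequence has a further subsequence along which the condition of Theorem~\ref{thm:main} holds almost surely. This proves convergence in probability. Under the integral condition these probabilities are summable, and the convergence is almost sure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
Write $u^t$ for the function \eqref{uD}. For $t\le1/2$ and fixed $z$, choose $R_1>1$, independent of $t$, such that $U(w)-t\log|w-z|\ge U(z)$ whenever $|w-z|\ge R_1$. By the maximum principle, every Jordan curve surrounding $z$ contains a point where $U\ge U(z)$. Hence
$$
u^t(z)\ge U(z)-t\log R_1 .
$$

Apply Theorem~\ref{thm:random}(a) to the derivatives of order $k_n+l_n$, where $l_n=\lfloor tn\rfloor$ and $t=1/2,1/3,\dots$. In the case of convergence in probability, pass to a subsequence along which all these limits hold almost surely. Let $v$ be a subsequential limit of $n^{-1}\log|G_n|$, where $G_n=P_n^{(k_n)}/k_n!$. Cauchy's estimate and \eqref{hartogs} give $v\le U$ almost everywhere. Cauchy's estimate also gives
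$$
\frac{|P_n^{(k_n+l_n)}(z)|}{(k_n+l_n)!}\le\frac{|G_n^{(l_n)}(z)|}{l_n!}\le r^{-l_n}\max_{|w-z|\le r}|G_n| .
$$
So for almost every $z$ and every $r>0$ we have $u^t(z)\le\max_{|w-z|\le r}v-t\log r$. Letting $t\to0$ and then $r\to0$, we get $U\le v$ almost everywhere. Thus $v=U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
Let $J_n(w)=P_n(w)(w-X_n)^{-1}$ be the adjugate matrix. Its entries are polynomials in $w$, and
$$
\partial P_n/\partial\xi_{j,n}=-\tr(B_{j,n}J_n).
$$
Let $\ell$ be a deterministic linear functional on polynomials. With the other variables fixed, $g=\ell(P_n)$ is a polynomial in $\xi_{j,n}$ of degree at most $n$. The inequality $|g'|>e^{\eps n/2}|g|$ can hold only within distance $ne^{-\eps n/2}$ of a root of $g$. It therefore has probability at most $e^{-\eps n/2+o(n)}$. By the spanning assumption on the $B_{j,n}$, outside an event of probability $e^{-\eps n/2+o(n)}$ we have
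$$
\|\ell(J_n)\|\le e^{\eps n/2+o(n)}|\ell(P_n)| ,
$$
where $\ell$ acts on each entry and matrices carry the operator norm.

The norm on a disc $D$ of a polynomial of degree less than $d$ is at most $d$ times its maximum modulus at $d$ equally spaced points of $\partial D$. Take $d=O(n)$, and apply the last estimate to the functionals $G\mapsto G(a)$ and $G\mapsto T_nG(a)$ at these points $a$. By the Borel--Cantelli lemma, almost surely, for every rational disc $D$, every $\eps>0$ and all large $n$,
\begin{equation}\label{adj}
\|J_n\|_D\le e^{\eps n}\|P_n\|_D,\qquad \|T_nJ_n\|_D\le e^{\eps n}\|T_nP_n\|_D .
\end{equation}

Fix such a realization, a regular point $z\in D$ and $c<u(z)$. Apply Proposition~\ref{prop:pairing} with $E_n=\{0\}$. The part of $\Lambda_n$ that comes from $P_n$ is $\tr(w-X_n)^{-1}$. By the resolvent identity, its contribution to $\Phi_n(\zeta)$ is
$$
-\tr\Bigl[(\zeta-X_n)^{-1}\int_{\Gamma_0}K_n(z,w)\,\Pi_n(w)J_n(w)\,dw\Bigr].
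$$
By Lemma~\ref{lem:mult} and \eqref{adj}, the integral has norm at most $e^{\eps n+o(n)}\|T_nP_n\|_D$. For $\zeta\in\gamma_n$, let $B$ be the disc from property (iv). Then \eqref{adj}, \eqref{hartogs} and (iv) give
$$
\|(\zeta-X_n)^{-1}\|\le\frac{e^{\eps n}\|P_n\|_B}{|P_n(\zeta)|}\le e^{2\eps n+o(n)} .
$$
The other contributions to $\Phi_n$ come from the points $0$ and $z$ and from $\beta_1$. As in the proof of Theorem~\ref{thm:main}, they are at most $e^{o(n)}\|T_nP_n\|_D$ on $\gamma_n$. Hence
$$
e^{n(c-2\eps)}\le e^{3\eps n+o(n)}\|T_nP_n\|_D ,
$$
and Lemma~\ref{lem:reduction} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HH}]
It remains to compute $u$. Write $w=\xi+i\eta$ and $z=x+iy$.

(a) Here $\tau=-1$, the admissible contours run in the vertical direction, and $f=U+\frac12\Re(w-z)^2$. We have $U=(|w|^2-1)/2$ in the unit disc and $U=\log|w|$ outside it. The gradient of $U$ is Lipschitz with constant $1$. So $f$ is concave on vertical lines and convex on horizontal lines.

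The point $w_0$ defined by $z=w_0+1/w_0$, $|w_0|\ge1$, is stationary for $f$. The vertical line through $w_0$ is admissible, and every admissible contour meets the horizontal line through $w_0$. Therefore
$$
u(z)=f(w_0)=\log|w_0|+\Re\frac1{2w_0^2}.
$$
This is the potential $\int\log|z-\xi|\,\frac{\sqrt{4-\xi^2}}{2\pi}\,d\xi$ of the semicircle law.

(b) Here $\tau=1$ and $f=U-\frac12(\xi-x)^2+\frac12(\eta-y)^2$. Let $|z|<1$. On the real line $U\le\xi^2/4-1/2$, with equality on $[-2,2]$. So the maximum of $f$ on $\R$ is
$$
f(2x)=(|z|^2-1)/2 .
$$
The Cauchy transform $G$ of $\mu$ satisfies $G+1/G=w$ and $|G|<1$ off the real line. Hence, for $\eta\ne0$,
$$
\frac{\partial^2U}{\partial\eta^2}=-\Re G'=-\Re\frac{G^2}{G^2-1}\ge-\frac12 .
$$
Thus $\eta\mapsto f(2x+i\eta)$ is convex on each half-line. Its right and left derivatives at $\eta=0$ are $\sqrt{1-x^2}-y>0$ and $-\sqrt{1-x^2}-y<0$. It therefore attains its minimum at $\eta=0$. Every admissible contour meets this vertical line, so $u(z)=(|z|^2-1)/2$ in the unit disc. Consequently $\nu$ has density $1/\pi$ there, and this accounts for its whole mass.
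\end{proof}

\begin{thebibliography}{99}

\bibitem{ANP} J.~Angst, O.~Nguyen, G.~Poly, Convergence of higher derivatives of random polynomials with independent roots, preprint.

\bibitem{AG} D.~H.~Armitage, S.~J.~Gardiner, Classical Potential Theory, Springer, 2001.

\bibitem{AMMT} M.~J.~Atia, A.~Mart\'{\i}nez-Finkelshtein, P.~Mart\'{\i}nez-Gonz\'alez, F.~Thabet, Quadratic differentials and asymptotics of Laguerre polynomials with varying complex parameters, J. Math. Anal. Appl. 416 (2014); arXiv:1311.0372.

\bibitem{BS} Z.~Bai, J.~W.~Silverstein, Spectral Analysis of Large Dimensional Random Matrices, 2nd ed., Springer, 2010.

\bibitem{BHS} R.~B\o gvad, C.~H\"agg, B.~Shapiro, Rodrigues' descendants of a polynomial and Boutroux curves, Constr. Approx. 59 (2024).

\bibitem{CM} K.~Cho, K.~Matsumoto, Intersection theory for twisted cohomologies and twisted Riemann's period relations I, Nagoya Math. J. 139 (1995).

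\bibitem{FY} R.~Feng, D.~Yao, Zeros of repeated derivatives of random polynomials, Anal. PDE 12 (2019).

\bibitem{GR} A.~A.~Gonchar, E.~A.~Rakhmanov, Equilibrium distributions and the rate of rational approximation of analytic functions, Mat. Sb. 134 (1987).

\bibitem{HH} B.~C.~Hall, C.-W.~Ho, The heat flow conjecture for polynomials and random matrices, arXiv:2202.09660.

\bibitem{HHJK1} B.~C.~Hall, C.-W.~Ho, J.~Jalowy, Z.~Kabluchko, Zeros of random polynomials undergoing the heat flow, arXiv:2308.11685.

\bibitem{HHJK2} B.~C.~Hall, C.-W.~Ho, J.~Jalowy, Z.~Kabluchko, Roots of polynomials under repeated differentiation and repeated applications of fractional differential operators, arXiv:2312.14883.

\bibitem{Hor} L.~H\"ormander, The Analysis of Linear Partial Differential Operators I, Springer, 1983.

\bibitem{HK} J.~Hoskins, Z.~Kabluchko, Dynamics of zeroes under repeated differentiation, Exp. Math. 32 (2023).

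\bibitem{Kab} Z.~Kabluchko, Critical points of random polynomials with independent identically distributed roots, Proc. Amer. Math. Soc. 143 (2015).

\bibitem{KM} A.~B.~J.~Kuijlaars, K.~T.-R.~McLaughlin, Asymptotic zero behavior of Laguerre polynomials with negative parameter, Constr. Approx. 20 (2004).

\bibitem{MFR} A.~Mart\'{\i}nez-Finkelshtein, E.~A.~Rakhmanov, Flow of the zeros of polynomials under iterated differentiation, arXiv:2408.13851.

\bibitem{MV} M.~Michelen, X.-T.~Vu, Zeros of a growing number of derivatives of random polynomials with independent roots, Proc. Amer. Math. Soc. 152 (2024).

\bibitem{OS} S.~O'Rourke, S.~Steinerberger, A nonlocal transport equation modeling complex roots of polynomials under differentiation, Proc. Amer. Math. Soc. 149 (2021).

\bibitem{Ran} T.~Ransford, Potential Theory in the Complex Plane, Cambridge University Press, 1995.

\bibitem{Stahl} H.~Stahl, Orthogonal polynomials with complex-valued weight function I, II, Constr. Approx. 2 (1986).

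\bibitem{Ste} S.~Steinerberger, A nonlocal transport equation describing roots of polynomials under differentiation, Proc. Amer. Math. Soc. 147 (2019).

\bibitem{Why} G.~T.~Whyburn, Analytic Topology, American Mathematical Society, 1942.

\end{thebibliography}

\end{document}
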